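# On the singularity probability of random matrices with correlated entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf X$ be an $n\times n$ matrix with bounded integer entries and independent pairs $(X_{jk},X_{kj})$. Suppose that no off-diagonal entry takes any one value with probability greater than $\alpha$, and let $\mathbf M_n$ be an integer matrix of polynomial norm. We show that, if the correlations within the pairs stay away from $-1$, then
$$\mathbb P(\det(\mathbf X+\mathbf M_n)=0)\le(\alpha+o(1))^n .$$
The base $\alpha$ is optimal. The bound also holds for tournaments and for skew-symmetric matrices of even order. As an application, a random sign matrix with any correlation $\rho\in(-1,1)$ between transposed entries is singular with probability $(2+o(1))n^22^{-n}$.

## 1. Introduction

Let $\mathbf W=\mathbf X+\mathbf M_n$, where $\mathbf M_n$ is a non-random $n\times n$ integer matrix with $\|\mathbf M_n\|\le Kn^Q$ and $\mathbf X$ satisfies the following conditions **(D)**:

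a) the pairs $(X_{jk},X_{kj})$, $j<k$, and the diagonal entries are mutually independent;

b) all entries are integers with $|X_{jk}|\le K$;

c) $\max_a\mathbb P(X_{jk}=a)\le\alpha<1$ for $j\ne k$.

The entries need not be identically distributed, and the joint law within a pair is unrestricted. A skew-symmetric matrix of odd order may satisfy (D) and is always singular, so a further assumption is needed. Any one of the following suffices.

**(A1)** $\max_a\mathbb P(X_{jk}+X_{kj}=a)\le\beta<1$ for all $j<k$.

**(A2)** The sums $X_{jk}+X_{kj}$, $j<k$, are non-random, and $\operatorname{rank}(\mathbf W+\mathbf W^T)\ge0.9n$ almost surely.

**(A3)** $\mathbf W$ is skew-symmetric and $n$ is even.

Condition (A1) holds whenever the correlation coefficients of the pairs are bounded away from $-1$. Write $s_n(\mathbf W)$ for the least singular value.

**Theorem 1.1.** *Assume (D) and one of (A1)–(A3). For every $\varepsilon>0$ and all $n\ge n_0(\varepsilon,\alpha,\beta,K,Q)$,*
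$$\mathbb P(s_n(\mathbf W)=0)\le(\alpha+\varepsilon)^n .$$

*Remark.* The base cannot be lowered, since $\mathbf M_n$ may cancel the most likely values in one row. A zero row also shows that the theorem gives the exact exponential rate in the following unshifted models:

- the adjacency matrix of a uniform random tournament, $(1/2+o(1))^n$;
- the adjacency matrix of $G(n,p)$ with $p\le1/2$, $(1-p+o(1))^n$;
- skew-symmetric matrices of even order with entries uniform on $\{-1,0,1\}$, $(1/3+o(1))^n$.

In Section 3 we go beyond the exponential rate when neither entry of a pair determines the other. For signs with correlation $|\rho|<1$ the singularity probability is $2n(n-1)2^{-n}(1+O(e^{-cn}))$.

Götze, Naumov and Tikhomirov [5] proved $\mathbb P(s_n\le n^{-B})\le Cn^{-A}$ for shifted matrices with correlated pairs. Nguyen and O'Rourke [13] obtained polynomial bounds for identically distributed pairs. Sharp results have been available, to our knowledge, only for independent entries and for symmetric matrices.

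For independent signs, the exponential bound of Kahn, Komlós and Szemerédi [10] was improved in [1, 20], and K. Tikhomirov [22] found the rate $(1/2+o(1))^n$. Jain, Sah and Sawhney [9] treated general discrete laws. Hu, Song and Wu [8] proved the asymptotic $(2+o(1))n^22^{-n}$.

For symmetric signs, almost sure invertibility is due to Costello, Tao and Vu [4], and the exponential bound to Campos, Jenssen, Michelen and Sahasrabudhe [2]; see [11] for more general entries. The sharp rates for uniform and biased symmetric signs appear in [16].

These special cases are not claimed as new. Our proof does not use [8] or [16], and we have not compared it with their methods. Unlike [5], we treat only bounded integer entries and exact singularity. For some unshifted non-uniform laws the true base is smaller than $\alpha$, see [9, 16].

The proof is arithmetic. Singularity forces a row or a column into a lattice of index $n^{cn}$, and we show that such a lattice contains only $e^{o(n)}$ of its possible values. The main external tool is the reverse Minkowski theorem of Regev and Stephens-Davidowitz [17]. We also borrow several ideas:

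- canonical filtrations of lattices [6];
- the recovery of a hidden lattice from a few of its vectors [15];
- the fingerprint scheme of the container method, used for symmetric matrices in [3];
- dissociated sets [21];
- the restriction to primes dividing an already exposed minor [14];
- the replacement of rows by lazy ones [7, 10, 20].

Throughout, $n$ is large and constants may depend on all fixed parameters. We take $K$ to be an integer, put $\kappa=(2K)!$, and enlarge $Q\ge2$ so that $|W_{jk}|\le(n/2)^Q$. Statements assuming only (D) then apply also to $\mathbf W^T$ and to principal submatrices of order at least $n/2$. An event is *negligible* if its probability is at most $e^{-cn^2}$. A *cube* is an integer translate of $\{-K,\dots,K\}^n$, and $|x|$ is the Euclidean norm. We often use Odlyzko's bound: a vector with independent coordinates and atoms at most $\alpha$ lies in an affine subspace of codimension $d$ with probability at most $\alpha^d$.

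The determinant of a lattice is its covolume in its span. For a subspace $V\subset\mathbb Q^n$ let $h(V)=\log\det(V\cap\mathbb Z^n)\ge0$, and let $\mathbb Z^n/V$ be the orthogonal projection of $\mathbb Z^n$ onto $V^\perp$. The invariant factors $d_1,\dots,d_n\ge0$ of an integer matrix are ordered so that $d_{j+1}\mid d_j$. We put $\nu=d_2\cdots d_n$, the greatest common divisor of the minors of order $n-1$, with $\nu=\infty$ if they all vanish. Finally, $\mathbf W_{(i)}$ is $\mathbf W$ with row and column $i$ removed.

## 2. Proof of the main result

Put $\lambda=(\log n)^{1/5}$ and $\mathcal B=\{-2K,\dots,2K\}^n$. Auxiliary facts are collected in the Appendix. We first show that subspaces of small height with many points in $\mathcal B$ can be approximated from a small family.

**Lemma 2.1.** *For every $\varepsilon>0$ there are $\theta>0$ and a family $\mathcal F$ of $e^{o(n^2)}$ subspaces of $\mathbb Q^n$ with the following properties.*

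*(i) Each $U\in\mathcal F$ contains at least $\theta n$ linearly independent integer vectors of length at most $n^2$.*

*(ii) If $h(V)\le\lambda n$ and $|V\cap\mathcal B|\ge e^{\varepsilon n}$, then $\dim(U+V)\le\dim V+n/\lambda$ for some $U\in\mathcal F$.*

*Proof.* Define $\theta$ by $(4K+1)^{2\theta}=e^{\varepsilon/2}$. Put $\tau=\lambda^2$ and $f(U)=h(U)+\tau\dim U$. Call $U$ *closed* if $f(U')\ge f(U)$ for all $U'\supset U$. Let $\overline U$ minimize $f$ among the subspaces containing $U$, with least dimension and ties broken by a fixed rule. Then $\overline U$ is closed.

If $U\subset V'$ and $V'$ is closed, then (4.2) gives
$$f(\overline U\cap V')\le f(\overline U)+f(V')-f(\overline U+V')\le f(\overline U),$$
and hence $\overline U\subset V'$.

Let $V$ be as in (ii). Since $f(\overline V)\le f(V)\le2\tau n$, we have $\dim\overline V-\dim V\le h(V)/\tau\le n/\lambda$. We construct closed subspaces $0=U_0\subset U_1\subset\dots\subset\overline V$, stopping when the dimension exceeds $2\theta n$.

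Given $U_i$, call $U'\supset U_i$ a *small extension* if
$$\dim U'-\dim U_i\le\lambda\quad\text{and}\quad f(U')-f(U_i)\le\lambda\tau .$$
As $U_i$ is closed, every rank $r$ sublattice of $\Gamma=\mathbb Z^n/U_i$ has determinant at least $e^{-\tau r}$. In particular, nonzero vectors of $\Gamma$ have length at least $e^{-\tau}$. A small extension corresponds to a sublattice of rank at most $\lambda$ and determinant at most $e^{\lambda\tau}$. By (4.3), it is spanned by vectors of length at most $\exp(3\lambda^3)=n^{o(1)}$.

By Lemma 4.1, $\Gamma$ has at most $e^{\sqrt n}$ such vectors. The small extensions together therefore contain at most
$$e^{\lambda\sqrt n}(4K+1)^{2\theta n+\lambda}<e^{\varepsilon n}$$
points of $\mathcal B$. Choose $x_i\in V\cap\mathcal B$ outside all of them, and let $U_{i+1}=\overline{U_i+\mathbb Qx_i}$.

Both $f$ and the dimension are non-decreasing along this sequence, and $U_{i+1}$ is not a small extension. So $f+\tau\dim$ increases by at least $\lambda\tau$ at each step. Since $f(U_i)\le f(\overline V)\le2\tau n$, there are at most $3n/\lambda$ steps. The final subspace $U$ is determined by the chosen points, so there are $e^{O(n^2/\lambda)}$ possibilities for it. Let these form $\mathcal F$.

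Property (ii) follows from $U\subset\overline V$. For (i), the lattice $U\cap\mathbb Z^n$ has rank $r>2\theta n$, determinant at most $e^{2\tau n}$, and successive minima at least $1$. By (4.3), at least half of its minima are at most $re^{4\tau n/r}\le n^2$. ∎

**Lemma 2.2.** *Assume (D), and let $U$ be a fixed subspace satisfying (i) of Lemma 2.1. There is $B=B(\theta,K,Q)\ge3$ such that, for each $0<\delta\le\theta/4$, the following holds outside a negligible event, uniformly in $U$. There are an integer $1\le t\le n^B$, an integer matrix $\mathbf Z$ with $\|\mathbf Z\|\le n^B$, and a set $S$ with $|S|\le3\delta n$, such that*
$$\operatorname{Im}(t\mathbf I-\mathbf W\mathbf Z)\subset U+\mathbb Q^S .$$

*Proof.* Let $c_1,\dots,c_n$ be the columns of $\mathbf W$, and let $u_1,\dots,u_r$, $r=\lceil\theta n\rceil$, be the given vectors of $U$. Put $N=n^b$ with $b=\lceil2(Q+2)/\theta\rceil$.

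Take a maximal set $I$ such that no nontrivial integer combination $\sum_{i\in I}z_ic_i$ with $|z_i|\le N$ lies in $U$. The sums $\sum_Iz_ic_i+\sum_ky_ku_k$ with integer coefficients in $[0,N]$ are distinct. They lie in a set of at most $(Nn^{Q+2})^n$ integer points, so $|I|\le n-\theta n/2$. By maximality, each $j\notin I$ satisfies
$$t_jc_j\in\sum_{i\in I}z_ic_i+U,\qquad 1\le t_j\le N,\quad|z_i|\le N. \tag{2.1}$$

Fix a set $J$ of size $\lceil\delta n\rceil$, and let $\pi$ denote restriction to the coordinates in $J^c$. For $1\le t\le N$ put
$$T_t=\{x\in\mathbb Z^{J^c}:\ tx\in\pi\mathbf Wz+\pi U\text{ for some }z\in\mathbb Z^{J^c},\ |z|_\infty\le N\}.$$
These sets depend only on $\mathbf W_{J^c\times J^c}$. The vectors $\pi c_j$, $j\in J$, are independent of this block and of each other.

Condition on the block. If $\mathbb P(\pi c_j\in T_t)\le\alpha^{\delta n}$ for all $j\in J$ and all $t$, then the probability that every $\pi c_j$ lies in some $T_t$ is at most $(N\alpha^{\delta n})^{\delta n}$. By (2.1), this event does occur for any $J\subset I^c$. A union bound over $J$ shows that, outside a negligible event, there are $J,j,t$ with conditional probability $\mathbb P(\pi c_j\in T_t)>\alpha^{\delta n}$.

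Let $S'\subset J^c$ be maximal such that $T_t-T_t$ contains no nonzero vector of $\mathcal B$ supported on $S'$. Once the coordinates outside $S'$ are fixed, at most one possible value of $\pi c_j$ lies in $T_t$. Hence $|S'|<\delta n$. Put $S=S'\cup J$.

For $i\notin S$, maximality gives an integer $y_i$ with $0<|y_i|\le2K$ and an integer vector $z$ with $|z|_\infty\le2N$ such that $ty_ie_i-\mathbf Wz\in U+\mathbb Q^S$. Take $(\kappa/y_i)z$ as column $i$ of $\mathbf Z$, and take zero columns for $i\in S$. The assertion holds with $\kappa t$ in place of $t$ and $B=b+2$. ∎

The next proposition is the core of the argument.

**Proposition 2.3.** *Assume (D) and let $\varepsilon>0$. Outside a negligible event, the following statements hold.*

*(a) If a lattice $H$ with $\mathbf W\mathbb Z^n\subset H\subset\mathbb Z^n\cap\operatorname{Im}\mathbf W$ contains at least $e^{\varepsilon n}$ points of some cube, then $\det H\le n^{\varepsilon n}$.*

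*(b) If at least $e^{\varepsilon n}$ points of some cube have the form $\mathbf Wz$ with $z$ real and $|z|\le n^{Q+5}$, then the product of the nonzero singular values of $\mathbf W$ is at least $n^{n/5}$.*

*Proof.* We may assume $\varepsilon\le1/100$. Take $\theta$ and $\mathcal F$ from Lemma 2.1 with $\varepsilon/2$, and $B$ from Lemma 2.2. Put $B_1=B+Q+2$ and $\delta=\min\{\theta/4,\varepsilon/(20B_1)\}$. Discard the exceptional events of Lemma 4.2, and those of Lemma 2.2 for all $U\in\mathcal F$. Their union is negligible.

In (a) put $\mathbf R=0$. In (b) put $H=\mathbb Z^n\cap\operatorname{Im}\mathbf W$ and $\mathbf R=n^{-Q-5}\mathbf W^+$, where $\mathbf W^+$ is the pseudoinverse. Write $\det_*$ for determinants in the Euclidean norm $|x|_*^2=|x|^2+|\mathbf Rx|^2$. For a lattice $\Lambda$ with span $V$,
$$\det\nolimits_*\Lambda=g(V)\det\Lambda,\qquad g(V)=\prod_j\bigl(1+s_j(\mathbf R|_V)^2\bigr)^{1/2}.$$
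We shall prove
$$\det\nolimits_*H\le n^{\varepsilon n}. \tag{2.2}$$

*Step 1: a dense sublattice.* Choose $\Lambda\subset H$ minimizing $\log\det_*\Lambda-\lambda\operatorname{rank}\Lambda$. Then $\Lambda$ is primitive in $H$ and $\det_*\Lambda\le e^{\lambda n}$. Every rank $r$ sublattice of $H/\Lambda$, in the quotient norm, has determinant at least $e^{\lambda r}$.

Differences of the given points have $*$-norm at most $3K\sqrt n$. By Lemma 4.1, these points lie in $e^{o(n)}$ cosets of $\Lambda$. So $V=\operatorname{span}\Lambda$ contains at least $e^{\varepsilon n/2}$ points of $\mathcal B$, and $h(V)\le\lambda n$.

Apply Lemmas 2.1 and 2.2, and put $\mathbf\Omega=t\mathbf I-\mathbf W\mathbf Z$. Then $\|\mathbf\Omega\|\le n^{B_1}$, and $V_0=\mathbf\Omega^{-1}(V)$ has codimension $d\le n/\lambda+3\delta n\le4\delta n$.

*Step 2: a dense lattice of almost full rank.* Let $\Lambda_0=\{x\in\mathbb Z^n:\mathbf\Omega x\in\Lambda\}$, which spans $V_0$. The map induced by $\mathbf\Omega$ embeds the rank $d$ lattice $\mathbb Z^n/V_0$ into $\mathbb Z^n/V$. By (4.1),
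$$e^{-h(V)}\le n^{B_1d}e^{-h(V_0)}.$$
Also $[V_0\cap\mathbb Z^n:\Lambda_0]\le[V\cap\mathbb Z^n:\Lambda]$. Together these give
$$\det\Lambda_0\le n^{B_1d}\det\Lambda. \tag{2.3}$$

For $x\in V_0$ we have $t\mathbf Rx=\mathbf{RWZ}x+\mathbf R\mathbf\Omega x$, with $\mathbf\Omega x\in V$ and $\|\mathbf{RW}\|\le1$. Thus $\mathbf R|_{V_0}$ is a map of norm at most $2n^{B_1}$ followed by the block map $[\mathbf I,\ \mathbf R|_V]$. The singular values of the latter are at least $1$, and their product is $g(V)$. So the product of the $k$ largest singular values of $\mathbf R|_{V_0}$ is at most $(2n^{B_1})^kg(V)$. By Lemma 4.2(i), at most $\delta n$ of them exceed $1$. Therefore
$$g(V_0)\le2^n(2n^{B_1})^{\delta n}g(V). \tag{2.4}$$

*Step 3: return to $H$.* For $x\in\Lambda_0$ we have $tx=\mathbf{WZ}x+\mathbf\Omega x\in H$. Hence $V_0\subset\operatorname{Im}\mathbf W$, and $\Lambda_0/(\Lambda_0\cap H)$ embeds in the $t$-torsion of $\mathbb Z^n/H$. By Lemma 4.2(ii),
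$$[\Lambda_0:\Lambda_0\cap H]\le[\mathbb Z^n:\mathbf W\mathbb Z^n+t\mathbb Z^n]\le\kappa^nn^{B\delta n}.$$
Adding at most $d$ columns of $\mathbf W$ to $\Lambda_0\cap H$ gives a sublattice of finite index in $H$. Each column has $*$-norm at most $n^{Q+1}$. With (2.3) and (2.4) we obtain
$$\det\nolimits_*H\le n^{10B_1\delta n}e^{O(\lambda n)}\le n^{\varepsilon n}.$$

This proves (2.2) and (a). In case (b), (2.2) gives $\prod_{s_j>0}\max\{1,n^{-Q-5}s_j^{-1}\}\le n^{\varepsilon n}$, where $s_j=s_j(\mathbf W)$. At most $\delta n$ of the $s_j$ are at most $n^{1/4}$. The product of the nonzero ones is therefore at least
$$n^{(1-\delta)n/4-(Q+5)\delta n-\varepsilon n}\ge n^{n/5}.$$
∎

We now apply this to matrices whose cokernel is nearly cyclic.

**Lemma 2.4.** *Assume (D), let $\varepsilon>0$, and fix cubes $\mathcal K,\mathcal K'$. Outside a negligible event, the following holds whenever $\nu(\mathbf W)<n^{n/100}$.*

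*(i) If $\mathbf W$ is invertible, there are sets $T,T'$ of size at most $e^{\varepsilon n}$, determined by $\mathbf W$, with this property. If $x\in\mathcal K$, $y\in\mathcal K'$, $|\mathbf W^{-1}x|\le n^{Q+5}$ and $y^T\mathbf W^{-1}x\in\mathbb Z$, then $x\in T$ or $y\in T'$.*

*(ii) If $\mathbf W$ is skew-symmetric and singular, at most $e^{\varepsilon n}$ points of $\mathcal K$ have the form $\mathbf Wz$ with $|z|\le n^{Q+5}$.*

*Proof.* (i) If $|\det\mathbf W|<n^{n/5}$, use Proposition 2.3(b). Otherwise $q_0=d_1/d_2\ge n^{18n/100}$.

Write $\mathbf W=\mathbf P\operatorname{diag}(d_j)\mathbf P'$ with unimodular $\mathbf P,\mathbf P'$. Let $\ell(x)$ and $\ell'(y)$ be the first coordinates of $\mathbf P^{-1}x$ and $(\mathbf P')^{-T}y$. Since $q_0$ divides $d_1/d_j$ for $j\ge2$,
$$d_1\,y^T\mathbf W^{-1}x\equiv\ell(x)\ell'(y)\pmod{q_0}.$$
Hence one of $\ell(x)$, $\ell'(y)$ is divisible by a divisor of $q_0$ of size at least $n^{9n/100}$. By Lemma 4.4, it is divisible by some $q\ge n^{\gamma n}$ from a set of at most $e^{\varepsilon n/2}$ divisors of $q_0$. Here $\gamma=\gamma(\varepsilon,Q)>0$.

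The lattice $\{x:q\mid\ell(x)\}$ has index $q$ and contains $\mathbf W\mathbb Z^n$. By Proposition 2.3(a) with parameter $\min\{\varepsilon,\gamma\}/2$, it contains at most $e^{\varepsilon n/2}$ points of $\mathcal K$. The same argument applies to $\ell'$ and $\mathbf W^T$. Take the unions over $q$.

(ii) Here $\mathbf W$ has corank one. If $v$ is its primitive integer kernel vector, then $\operatorname{adj}\mathbf W=\pm\nu vv^T$. So the product of the nonzero singular values is $\nu|v|^2$, while $\det(\mathbb Z^n\cap\operatorname{Im}\mathbf W)=|v|$. If the assertion failed, Proposition 2.3 would give both $|v|\le n^{n/100}$ and $\nu|v|^2\ge n^{n/5}$, a contradiction. ∎

**Lemma 2.5.** *Assume (D). For every $\varepsilon>0$ there is $\delta>0$ such that*
$$\mathbb P\bigl(\nu(\mathbf W)\ge n^{n/100}\text{ and fewer than }\delta n\text{ of the }\mathbf W_{(i)}\text{ are singular}\bigr)\le\alpha^ne^{\varepsilon n}.$$

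*Proof.* Choose $\delta$ so that Lemma 4.3(ii) holds with $\varepsilon/4$ and $2\delta$, and discard its exceptional event. On the event in question $\nu$ is finite. Let $x^{(i)}$ be column $i$ without its diagonal entry, and put $L_i=\mathbf W_{(i)}\mathbb Z^{n-1}$.

For a prime $p\mid\nu$, let $q_p$ and $\nu_p$ be the $p$-parts of $d_2$ and $\nu$. Call $i$ *good for $p$* if
$$\kappa x^{(i)}\in L_i+q_p\mathbb Z^{n-1}.$$
There are at least $2\delta n$ good indices. If $q_p\le2K$, all indices are good. Otherwise take $w\not\equiv0\pmod p$ with $\mathbf Ww\equiv0\pmod{q_p}$. Then $w_ix^{(i)}\in L_i+q_p\mathbb Z^{n-1}$, and Lemma 4.3(ii) gives $2\delta n$ indices with $\gcd(w_i,q_p)\mid\kappa$.

For each $p$, at least $\delta n$ good indices have $\mathbf W_{(i)}$ invertible. By averaging, there is an $i$ with $\mathbf W_{(i)}$ invertible such that the primes for which $i$ is good satisfy $\sum\log\nu_p\ge\delta\log\nu$. Note that $\nu$ divides $\det\mathbf W_{(i)}$. By Lemma 4.4, we can select a set $\mathcal P$ of these primes such that:

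- $\prod_{\mathcal P}\nu_p\ge n^{\gamma n}$, where $\gamma=\gamma(\varepsilon,\delta,Q)>0$;
- $q=\prod_{\mathcal P}q_p$ belongs to a set of at most $e^{\varepsilon n/4}$ numbers determined by $\mathbf W_{(i)}$.

The kernel of $\mathbf W$ modulo $q$ has $q\prod_{\mathcal P}\nu_p$ elements. At least a fraction $1/q$ of them vanish at $i$, and these give kernel vectors of $\mathbf W_{(i)}$. Hence $L_i+q\mathbb Z^{n-1}$ has index at least $n^{\gamma n}$. By the Chinese remainder theorem, $x^{(i)}$ belongs to
$$H_q=\{x\in\mathbb Z^{n-1}:\kappa x\in L_i+q\mathbb Z^{n-1}\}.$$
This lattice contains $L_i$ and has index at least $\kappa^{-n}n^{\gamma n}$.

Apply Proposition 2.3(a) to $\mathbf W_{(i)}$. Outside a negligible event, every $H_q$ of such index contains at most $e^{\varepsilon n/4}$ possible values of $x^{(i)}$. The vector $x^{(i)}$ is independent of $\mathbf W_{(i)}$ and has atoms at most $\alpha^{n-1}$. A union bound over $i$ and $q$ finishes the proof. ∎

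It remains to treat matrices with many singular principal minors. This is where (A1) and (A2) enter. Given a principal submatrix $\mathbf A$ of $\mathbf W$ and an index $i$, put that index last and write
$$\mathbf A=\begin{pmatrix}\mathbf C&x\\y^T&a\end{pmatrix}. \tag{2.5}$$

**Lemma 2.6.** *Assume (D) and either (A1) or (A2). Let $\delta>0$ and let $\mathbf A$ have order at least $0.9n$. Outside a negligible event determined by $\mathbf C$, the following holds. If $\mathbf C$ is invertible and at least $\delta n$ diagonal entries of $\mathbf G=\mathbf C^{-1}$ vanish, then*
$$\mathbb P(\det\mathbf A=0\mid\mathbf C)\le n^{-1/11}.$$

*Proof.* We first claim that, for fixed $\delta'>0$, it is negligible that $\mathbf C$ is invertible and $\mathbf G_{I\times I}$ is skew-symmetric for some $I$ with $\delta'n\le|I|\le n/10$.

The matrices $\mathbf G_{I\times I}$ and $\mathbf C_{I^c\times I^c}$ have equal nullity. By Lemma 4.2(i) and a union bound over $I$, we may assume that $\mathbf G_{I\times I}$ has rank at least $\delta'n/2$. Being skew-symmetric, it has an invertible principal submatrix $\mathbf G_{J\times J}$ with $|J|\ge\delta'n/2$. Then $\mathbf C_0=\mathbf C_{J^c\times J^c}$ is invertible, and its Schur complement $(\mathbf G_{J\times J})^{-1}$ is skew-symmetric.

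Let $x_j,y_j$ be the parts of column and row $j$ of $\mathbf C$ indexed by $J^c$. We get
$$C_{jk}+C_{kj}=y_j^T\mathbf C_0^{-1}x_k+y_k^T\mathbf C_0^{-1}x_j,\qquad j,k\in J,\ j\ne k. \tag{2.6}$$
Fix $J$ and condition on $\mathbf C_0$. Under (A1), the probability of (2.6) is at most $\beta^{|J|(|J|-1)/2}$.

Under (A2), the left side of (2.6) is non-random, and $y_j=\sigma_j-x_j$ with non-random $\sigma_j$. Split $J$ into halves $J_1,J_2$. For $j\in J_1$ and $k\in J_2$, relation (2.6) is an affine equation for $x_k$ with coefficient vector
$$f_j=\mathbf C_0^{-T}\sigma_j-(\mathbf C_0^{-1}+\mathbf C_0^{-T})x_j .$$
At most $0.2n+1$ indices have been removed from $\mathbf W$, so
$$\operatorname{rank}(\mathbf C_0^{-1}+\mathbf C_0^{-T})=\operatorname{rank}(\mathbf C_0+\mathbf C_0^T)\ge n/3 .$$
Each $f_j$ therefore lies in the span of the preceding ones with probability at most $\alpha^{n/5}$. Outside a negligible event, the $f_j$ span a space of dimension at least $|J_1|/2$. In that case (2.6) has probability at most $\alpha^{|J_1||J_2|/2}$. Summing over $J$ proves the claim.

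Now consider the coordinate pairs of the border $(x,y)$ in (2.5). For each pair, the values of probability at least $c=(1-\alpha)/(2(2K+1)^2)$ carry total mass greater than $\alpha$. They cannot all share a coordinate, so two of them differ in both coordinates.

There are boundedly many possible differences. Among the indices with $G_{jj}=0$ we can thus find a set $I$, with $c'n\le|I|\le n/10$, on which the difference is one fixed vector $(u,u')$ with $uu'\ne0$. Join $j,k\in I$ if $G_{jk}+G_{kj}\ne0$. This graph has a matching with at least $|I|/4$ edges. Otherwise the vertices missed by a maximal matching would contradict the claim.

Generate each pair indexed by $I$ as follows. With probability $2c$ it is *active* and is chosen uniformly from its two selected values; otherwise it follows the residual law. Except with exponentially small probability, a linear number of matching edges have two active endpoints.

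Condition on everything except the uniform choices. Then $y^T\mathbf Gx-a$ is a quadratic polynomial in independent fair bits. On each such edge it has the nonzero coefficient $uu'(G_{jk}+G_{kj})$. Apply Lemma 4.5(ii). ∎

*Proof of Theorem 1.1.* Fix $\varepsilon>0$. Let $p_m$ be the largest singularity probability of a principal submatrix of order $m$. Let $\mathbf A$ be such a submatrix with $0.9n\le m\le n$; under (A3), take $m$ even.

In the notation (2.5), let $\mathcal E_i$ be the event that $\mathbf A$ is singular and $x=\mathbf Cz$ for some $|z|\le m^{Q+4}$. It occurs whenever a unit kernel vector has $|v_i|\ge m^{-Q-4}$. Lemma 4.3(i) and Markov's inequality give
$$\mathbb P(\det\mathbf A=0)\le\alpha^me^{o(n)}+(\log n)^2\max_i\mathbb P(\mathcal E_i). \tag{2.7}$$

Fix $i$. Discard the exceptional events of Lemmas 2.4–2.6 for $\mathbf C$, and that of Lemma 4.3(i) for $\mathbf C^T$. They have total probability $O(\alpha^me^{\varepsilon n})$. Say that $\nu(\mathbf C)$ is *small* if it is less than $(m-1)^{(m-1)/100}$. If it is not small, Lemma 2.5 shows that at least $\delta(m-1)$ of the matrices $\mathbf C_{(j)}$ are singular. By Markov's inequality, this has probability at most $p_{m-2}/\delta$.

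Under (A1) or (A2) there are three cases.

1. $\mathbf C$ is singular. On $\mathcal E_i$, the vector $x$ is orthogonal to a left kernel vector of $\mathbf C$, which has at least $n/(2\log^2n)$ nonzero coordinates. By Lemma 4.5(i), the contribution is at most $n^{-1/3}p_{m-1}$.
2. $\mathbf C$ is invertible and $\nu(\mathbf C)$ is small. On $\mathcal E_i$ we have $y^T\mathbf C^{-1}x=a\in\mathbb Z$. Each of $x$ and $y$ has atoms at most $\alpha^{m-1}$, so Lemma 2.4(i) bounds the contribution by $2\alpha^{m-1}e^{\varepsilon n}$.
3. $\mathbf C$ is invertible and $\nu(\mathbf C)$ is not small. By Lemma 2.6, the contribution is at most $n^{-1/11}p_{m-2}/\delta$.

Under (A3), $\mathbf C$ is always singular. If $\nu(\mathbf C)$ is small, Lemma 2.4(ii) gives the bound $\alpha^{m-1}e^{\varepsilon n}$. Otherwise the argument of case 1 gives $n^{-1/3}p_{m-2}/\delta$.

Substituting in (2.7), we obtain
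$$p_m\le\alpha^me^{2\varepsilon n}+n^{-1/20}(p_{m-1}+p_{m-2}),$$
with the term $p_{m-1}$ absent under (A3). Iterate $\lfloor n/20\rfloor$ times and use $p_m\le1$ at the end. This gives $p_n\le2\alpha^ne^{2\varepsilon n}+n^{-cn}$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 3. Application to the elliptic sign ensemble

Let $\mathbf X^{(\rho)}$ have independent uniform signs on the diagonal and independent pairs with
$$\mathbb P(X_{jk}=a,\ X_{kj}=b)=\frac{1+\rho ab}4,\qquad a,b\in\{-1,1\}.$$

**Theorem 3.1.** *For every $\rho\in(-1,1)$ there is $c>0$ such that*
$$\mathbb P(\det\mathbf X^{(\rho)}=0)=2n(n-1)2^{-n}\bigl(1+O(e^{-cn})\bigr).$$
*For $\rho=\pm1$ the probability is $(1/2+o(1))^n$.*

The first assertion comes from a general result. We say that condition **(ND)** holds if
$$\mathbb P(X_{jk}=a\mid X_{kj})\le\beta<1\qquad\text{for all }j\ne k\text{ and all }a.$$
This implies (A1).

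**Theorem 3.2.** *Assume (D) and (ND). There are $k_0$ and $c>0$, depending only on $\alpha,\beta,K$, such that for large $n$ the following event has probability at most $\alpha^ne^{-cn}$: the matrix $\mathbf W$ is singular, but any $k_0$ rows and any $k_0$ columns are linearly independent.*

*Proof.* Take $\mu$ and $k_0$ from Lemma 4.6 with $\eta=\frac12(\alpha/4)^3$, and use the notation $Y$, $\psi$ and *spread* introduced there. Conditionally on the other rows, each row satisfies the hypothesis of that lemma. Thus, for spread $V$,
$$\mathbb P(\text{row }i\in V\mid\text{other rows})\le\eta\psi(V). \tag{3.1}$$

Put $c_0=\mu/4$ and $m=\lfloor n/2\rfloor$. Let $V$ be spread with $\psi(V)\ge e^{-c_0n}$, and let $Y_1,\dots,Y_m$ be copies of $Y$, independent of each other and of $\mathbf W$. A subspace of dimension less than $m$ contains $Y$ with probability at most $(1-\mu)^{n/2}\le\psi(V)/2$. So the $Y_j$ are linearly independent vectors of $V$ with probability at least $(\psi(V)/2)^m$.

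If this happens and the rows of $\mathbf W$ span $V$, then for some set $J$ of size $m$ the $Y_j$ and the rows outside $J$ span $V$. Applying (3.1) to the rows in $J$ gives
$$\mathbb P(\text{row space}=V)\le(2\eta)^m\sum_{|J|=m}\mathbb P(\text{the }Y_j\text{ and the rows outside }J\text{ span }V).$$
The sum of the right side over $V$ is at most $2^n(2\eta)^m\le(\alpha/2)^n$. The same holds for columns.

It therefore suffices to bound the event $\mathcal G$ that the row and column spaces are both spread with $\psi<e^{-c_0n}$. By (3.1), every event $\mathcal E$ determined by the rows other than $i$ satisfies
$$\mathbb P(\mathcal G\cap\mathcal E\cap\{\text{row }i\text{ lies in the span of the others}\})\le e^{-c_0n}\,\mathbb P(\mathcal E), \tag{3.2}$$
and likewise for columns.

On $\mathcal G$, choose a right kernel vector and an index $i$ where its modulus is largest. Use (2.5) with $\mathbf A=\mathbf W$. Then $x=\mathbf Cz$ with $|z|\le\sqrt n$, and column $i$ lies in the span of the others. Put $\varepsilon=c_0/10$.

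Consider the event that $\mathbf C$ is singular, or $\nu(\mathbf C)$ is not small, or $\mathbf C$ is exceptional for Lemma 2.4. By Theorem 1.1 and Lemma 2.5 it has probability $O(\alpha^ne^{\varepsilon n})$. It is determined by the columns other than $i$, so the column form of (3.2) applies.

In the remaining case $\mathbf C$ is invertible, so row $i$ also lies in the span of the other rows. Lemma 2.4(i) gives $x\in T$ or $y\in T'$. Each of these events has probability $O(\alpha^ne^{\varepsilon n})$. The first is determined by the rows other than $i$, and the second by the columns other than $i$. Applying (3.2) and summing over $i$, we get $\mathbb P(\mathcal G)=O(n\alpha^ne^{(\varepsilon-c_0)n})$. ∎

*Proof of Theorem 3.1.* There are $2n(n-1)$ events stating that two specified rows, or two specified columns, agree up to a specified sign. Each has probability $2^{-n}$. For $\rho=\pm1$, this lower bound and Theorem 1.1 suffice: (A1) holds for $\rho=1$ and (A2) for $\rho=-1$.

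Let $|\rho|<1$, and consider two distinct compatible events of this kind. At each of the at least $n-4$ indices not involved in them, they prescribe the values of two uniform signs whose correlation is $0$ or $\rho^2$. These prescriptions are independent for different indices. The intersection thus has probability at most $((1+\rho^2)/4)^{n-4}$. By Bonferroni's inequalities, the union has probability $2n(n-1)2^{-n}(1+O(e^{-cn}))$.

Condition (ND) holds with $\beta=(1+|\rho|)/2$. By Theorem 3.2, it remains to consider minimal dependent sets of $k$ columns or rows with $3\le k\le k_0$. For columns, the dependency has no zero coefficient and is determined by $k-1$ rows. At least $n-2k$ further rows, restricted to these columns, are independent uniform sign vectors. By Erdős's Littlewood–Offord bound, each satisfies the dependency with probability at most $\binom k{\lfloor k/2\rfloor}2^{-k}\le3/8$. Rows are treated in the same way, and the total contribution is $O(n^{2k_0}(3/8)^n)$. ∎

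## 4. Appendix

We use three standard facts about lattices. For $V\subset V'$, the image of $V'\cap\mathbb Z^n$ in $\mathbb Z^n/V$ has determinant $e^{h(V')-h(V)}$. Hence
$$\det\Gamma\ge e^{-h(V)}\quad\text{for every sublattice }\Gamma\subset\mathbb Z^n/V. \tag{4.1}$$
Heights are submodular [6]:
$$h(V+V')+h(V\cap V')\le h(V)+h(V'). \tag{4.2}$$
By Minkowski's second theorem, the successive minima of a rank $r$ lattice satisfy
$$m_1\cdots m_r\le r^{r/2}\det\Gamma. \tag{4.3}$$

The next lemma is [17, Theorem 1.2] after rescaling.

**Lemma 4.1.** *Let $\Gamma$ have rank at most $n$, and suppose that $\det\Gamma'\ge e^{\sigma\operatorname{rank}\Gamma'}$ for all sublattices $\Gamma'$. Then $\Gamma$ has at most*
$$\tfrac32\exp\{100\pi(\log n+2)^2e^{-2\sigma}L^2\}$$
*vectors of length at most $L$.*

For a prime $p$, let $p^*$ be the least power of $p$ exceeding $2K$. An entry of $\mathbf W$ is determined by its residue modulo $p^*$.

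**Lemma 4.2.** *Assume (D), and fix $\delta,B>0$. Outside a negligible event:*

*(i) at most $\delta n$ singular values of $\mathbf W$ are at most $n^{1/4}$;*

*(ii) $[\mathbb Z^n:\mathbf W\mathbb Z^n+t\mathbb Z^n]\le\kappa^nt^{\delta n}$ for all $1\le t\le n^B$.*

*Proof.* (i) Suppose that $|\mathbf Ww|\le n^{1/4}|w|$ on a subspace of dimension greater than $\delta n$, and put $l=\lfloor\delta n/4\rfloor$. A $d$-dimensional subspace contains a unit vector with a coordinate of modulus at least $\sqrt{d/n}$. We can therefore choose distinct $j_1,\dots,j_{2l}$ and unit vectors $w_a$ in our subspace such that $w_a$ vanishes at $j_1,\dots,j_{a-1}$ and $|w_a(j_a)|\ge\sqrt{\delta/2}$. Column $j_a$ is then within $Cn^{1/4}$ of the span of the columns outside $\{j_1,\dots,j_a\}$.

Fix the sequence of indices. For $l<a\le2l$, restrict to the rows in $I_a=\{j_{l+1},\dots,j_a\}^c$. The restricted span has codimension at least $l$ and is determined by $\mathbf W_{I_a\times I_a}$. The restricted column is independent of this block. Its coordinates are independent, have range at most $2K$, and have variance at least $(1-\alpha)/2$.

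Its mean squared distance to the span is thus at least $(1-\alpha)l/2$. By Talagrand's inequality for convex Lipschitz functions [19], the distance is at most $Cn^{1/4}$ with probability at most $e^{-cn}$. Expose the indices in decreasing order of $a$ and sum over the sequences. This gives the bound $n^{2l}e^{-cnl}$.

(ii) Suppose that $k=\lceil\delta n\rceil$ invariant factors are divisible by $p^*$. Then, modulo $p^*$, the columns in some set $J$ of size $k$ are combinations of the columns outside $J$. Take $J_1\subset J$ of size $\lfloor k/2\rfloor$, and restrict to the rows outside $J_1$.

The restricted columns outside $J$ are determined by $\mathbf W_{J_1^c\times J_1^c}$. They lie in a free direct summand of rank $n-k$ over $\mathbb Z/p^*$, whose elements are determined by $n-k$ suitable coordinates. Each column in $J_1$ lies in this summand with probability at most $\alpha^{k/2}$, independently.

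A union bound over $J$, $J_1$ and $p\le n^B$ shows that the event is negligible. Outside it, for each $p\le n^B$, all but at most $\delta n$ invariant factors have $p$-part dividing $\kappa$. The index equals $\prod_j\gcd(d_j,t)$, and (ii) follows. ∎

**Lemma 4.3.** *Assume (D).*

*(i) With probability at least $1-\alpha^ne^{o(n)}$, every unit vector in $\ker\mathbf W$ has at least $n/\log^2n$ coordinates of modulus at least $n^{-Q-4}$.*

*(ii) For every $\varepsilon>0$ there is $\delta>0$ such that the following holds with probability at least $1-\alpha^ne^{\varepsilon n}$. For every prime $p$, each $w\not\equiv0\pmod p$ with $\mathbf Ww\equiv0\pmod{p^*}$ has at least $\delta n$ coordinates not divisible by $p^*$.*

*Proof.* (i) Round the coordinates of an offending vector towards zero to multiples of $n^{-Q-4}$. The result $w$ is one of $e^{o(n)}$ vectors, and its support $S$ has size less than $n/\log^2n$. Moreover $|w|_\infty\ge1/(2\sqrt n)$ and $|\mathbf Ww|\le n^{-2}$. For fixed $w$, the rows outside $S$ satisfy $|\langle\text{row},w\rangle|\le n^{-2}$ independently, each with probability at most $\alpha$.

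(ii) Fix the support $S$ of $w$ modulo $p^*$, with $k=|S|<\delta n$. For $p\le2K$ there are at most $2K(4K^2)^k$ choices of $p$ and $w$. Each has probability at most $\alpha^{n-k}$.

For $p>2K$, the columns in $S$ are dependent modulo $p$. If they are dependent over $\mathbb Q$, replace $p$ by the least prime exceeding $2K$. Otherwise $p$ divides a nonzero minor formed by $k$ rows, which leaves at most $n^2$ choices once these rows are exposed.

At most $k$ further rows span the row space of this $n\times k$ matrix modulo $p$, and so determine a nonzero kernel vector. At least $n-3k$ rows outside $S$ remain unexposed. They are orthogonal to this vector modulo $p$ independently, each with probability at most $\alpha$.

The total cost of choosing $S$, the exposed rows, $p$ and $w$, together with the factor $\alpha^{-3k}$, is at most $e^{\varepsilon n}$ for small $\delta$. ∎

**Lemma 4.4.** *For every $\varepsilon>0$ there is $\eta>0$ such that, for $1\le D\le n^{(Q+1)n}$, at most $e^{\varepsilon n}$ divisors of $D$ have at most $\eta n$ distinct prime factors. Given nonnegative weights on the primes dividing $D$, some set of at most $\eta n$ of them carries at least a fraction $\eta/(4Q+4)$ of the total weight.*

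*Proof.* Write $D=\prod p^{a_p}$. Then $\sum_{p>\sqrt n}a_p\le2(Q+1)n$. So $D$ has at most $3(Q+1)n$ prime factors, which gives the second assertion. The number of divisors in the first assertion is at most
$$\eta^{-\eta n}\prod_p(1+\eta a_p)\le\eta^{-\eta n}n^{2\sqrt n}e^{2(Q+1)\eta n}.$$
∎

The next lemma consists of the Kolmogorov–Rogozin inequality [18] and a special case of [12, Theorem 1.6].

**Lemma 4.5.** *(i) If $x$ has independent coordinates with atoms at most $\alpha$, and $u$ has $r$ nonzero coordinates, then $\mathbb P(\langle u,x\rangle=0)\le C(\alpha)r^{-1/2}$.*

*(ii) Suppose that a real multilinear quadratic polynomial in independent fair bits has nonzero coefficients on $r$ disjoint pairs of variables. Then it vanishes with probability at most $Cr^{-1/10}$.*

Let $Y$ have independent coordinates equal to $0$ with probability $1-\mu$ and to each of $\pm1$ with probability $\mu/2$. Put $\psi(V)=\mathbb P(Y\in V)$. Call $V\subset\mathbb Q^n$ *spread* if $V^\perp$ contains a vector with more than $k_0$ nonzero coordinates. The last lemma follows Halász [7].

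**Lemma 4.6.** *For every $\eta>0$ and $\beta<1$ there are $\mu\in(0,1/4]$ and $k_0$ with the following property. Let $x$ take values in a cube and have independent coordinates, all but one with atoms at most $\beta$. Then $\mathbb P(x\in V)\le\eta\psi(V)$ for every spread $V$.*

*Proof.* Choose an integer vector $v\in V^\perp$ with $k>k_0$ nonzero coordinates which is orthogonal to no point of $\{-1,0,1\}^n\setminus V$. For $u\in\mathbb R/\mathbb Z$ put $F(u)=\sum_j\|uv_j\|^2$, where $\|\cdot\|$ is the distance to $\mathbb Z$.

Two independent copies of a coordinate with atoms at most $\beta$ differ by a nonzero divisor of $\kappa$ with probability at least $1-\beta$. Its characteristic function at $2\pi u$ therefore has modulus at most $e^{-c\|\kappa u\|^2}$, where $c=4(1-\beta)/\kappa^2\le1$. Fourier inversion gives
$$\mathbb P(x\in V)\le2\int e^{-cF},\qquad\psi(V)\ge\int e^{-40\mu F}.$$

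Let $m(t)$ be the measure of $\{F\le t\}$, and let $l$ be a positive integer. The function $\sqrt F$ is subadditive. The Raikov–Macbeath inequality $|A+B|\ge\min\{1,|A|+|B|\}$ on the circle thus gives $m(l^2t)\ge\min\{1,l\,m(t)\}$. Since $\int F=k/12$, we have $m(l^2t)<1$ for $t<k/(12l^2)$. Integrating over $t$,
$$\int e^{-cF}\le\frac1l\int e^{-cF/l^2}+e^{-ck/(12l^2)}.$$
Take $\mu=c/(48l^2)$. Then also $\psi(V)\ge(1-\mu)^k\ge e^{-ck/(24l^2)}$, and so
$$\mathbb P(x\in V)\le\bigl(2/l+2e^{-ck_0/(24l^2)}\bigr)\psi(V).$$
Choose $l$ large, and then $k_0$ large. ∎
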